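\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\title{On the existence problem in Littlewood--Offord theory\\ and dense block designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Littlewood--Offord theory bounds from above the probability that a random signed sum of $b$ vectors in $\Z^v$ vanishes. We study the opposite question: when does such a sum vanish at all, and what does a typical solution look like? We give deterministic conditions under which, as soon as $b\ge Cv\log b$, solutions exist and a random solution is subgaussian with an absolute constant. The second conclusion allows the theorem to be iterated, and this yields two applications. (i) A $2$-$(v,k,\lambda)$ design with $\eps v\le k\le(1-\eps)v$ exists whenever the divisibility conditions hold and the number of blocks is at least $C_\eps v\log v$. Fisher's inequality requires $v$ blocks, while the best previous sufficient bound, due to Kuperberg, Lovett and Peled, is a large power of $v$. As a consequence, for all but $v^{o(1)}$ values of $k$ in this range, the divisibility conditions are sufficient for \emph{every} $\lambda$. (ii) Every nearly uncorrelated pattern of pairwise intersection sizes is realized by $v$ dense subsets of a set of size $b\ge Cv\log v$, and here the order $v\log v$ is optimal.
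\end{abstract}

\section{Introduction}

\subsection{Littlewood--Offord theory}

Let $a_1,\dots,a_b\in\Z^v$ and let $\xi_1,\dots,\xi_b$ be independent Rademacher random variables. The Littlewood--Offord problem asks how large the probability
\begin{equation}\label{eq:LO}
\Pr(\xi_1a_1+\dots+\xi_ba_b=0)
\end{equation}
can be. Erd\H{o}s \cite{Erdos} showed that it is $O(b^{-1/2})$ if the $a_l$ are nonzero. Hal\'asz \cite{Halasz} obtained the bound $O_v(b^{-v/2})$ for vectors that span $\R^v$ robustly. The inverse theory of Tao and Vu \cite{TV} describes the coefficients for which \eqref{eq:LO} is large.

Ferber, Jain, Luh and Samotij \cite{FJLS} observed that applications usually need only two things: a Hal\'asz-type estimate for unstructured vectors, and a count of the structured ones that is good enough for a union bound. They used this scheme to bound the singularity probability of matrices with dependent entries, such as zero-one matrices with constant row sums. The sharp exponential rate for that model was later found by Jain, Sah and Sawhney \cite{JSS}. In related work, Ferber, Jain and Zhao \cite{FJZ} used Hal\'asz-type inequalities with $v$ comparable to $b$ to bound the number of Hadamard matrices from above.

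All of these results say that a system of equations has \emph{few} solutions in the discrete cube. For the systems that define combinatorial designs, the basic question is whether there is \emph{any} solution.

\subsection{The existence problem}

A lower bound on \eqref{eq:LO} is a local limit theorem, and it becomes difficult when $v$ is nearly as large as $b$. The Gaussian approximation to \eqref{eq:LO} is then no longer accurate up to a constant factor. There is also a second obstacle. To build a matrix with prescribed inner products one row at a time, one must solve a system whose coefficients are the earlier solutions. These have been conditioned on very unlikely events, so they cannot be treated as random.

Our first theorem deals with both obstacles. We state it in terms of the lattice generated by the rows of the matrix with columns $a_1,\dots,a_b$. We write $|u|$ for the Euclidean norm, $u_S$ for the restriction of $u$ to a set $S$ of coordinates, and $\|t\|$ for the distance from $t\in\R$ to $\Z$.

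\begin{definition}\label{def:main}
A \emph{binary lattice} is a group $\cL\subseteq\Z^b$ generated by at most $v$ linearly independent vectors in $\{0,1\}^b$. For $u\in\Span\cL$, let
\[
\Delta(u)=\Delta_{\cL}(u):=\min\big\{1,\ \dist(u,\cL)/\sqrt b\big\}.
\]
We call $\cL$ \emph{$K$-flat} if, for all $u\in\Span\cL$ and all nonempty $S\subseteq[b]$,
\[
|u_S|^2\le K\cdot\frac{v+|S|\log(eb/|S|)}{b}\cdot|u|^2 .
\]
A set $A\subseteq[b]$ is \emph{$\kappa$-good} for $\cL$ if, for every $u\in\Span\cL$, at least $\kappa b$ indices $l\in A$ satisfy $\|u_l\|\ge\kappa\Delta(u)$.
\end{definition}

Flatness says that no vector in the span is localized. Goodness says that a vector in the span is nearly integral on $A$ only if it is close to $\cL$.

\begin{theorem}[Balancing theorem]\label{thm:balance}
For all $K\ge1$ and $\kappa\in(0,1)$ there is a $C$ such that the following holds whenever $b\ge 2$ and $b\ge Cv\log b$. Let $\cL$ be a $K$-flat binary lattice. Let $\mu\in\{0,1,2\}^b$ have $\kappa$-good support, and suppose that $\langle\mu,y\rangle$ is even for every $y\in\cL$. Let $\xi\in\Z^b$ have independent coordinates, with $\xi_l$ a sum of $\mu_l$ independent Rademacher variables. Then
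\[
\Pr(\xi\perp\cL)\ge b^{-v}
\qquad\text{and}\qquad
\E\big[e^{\langle w,\xi\rangle}\mid\xi\perp\cL\big]\le e^{20|w|^2}\quad\text{for all }w\in\R^b .
\]
\end{theorem}

\begin{remark}
The first inequality implies the second only with an extra factor $b^v$. Over $v$ rows these factors would multiply to $b^{v^2}$, which is far too much for our union bounds. It is also essential that the constant $20$ does not depend on $K$ or $\kappa$. This is why the hypotheses do not deteriorate when the theorem is iterated.
\end{remark}

\subsection{Applications}

\subsubsection{Block designs}

A \emph{$2$-$(v,k,\lambda)$ design} is a list of $k$-element subsets of $[v]$, called blocks, such that each pair of points lies in exactly $\lambda\geq 1$ blocks. Repeated blocks are allowed. Every point then lies in $r$ blocks and there are $b$ blocks in total, where
\begin{equation}\label{eq:param}
r=\frac{\lambda(v-1)}{k-1},\qquad b=\frac{\lambda v(v-1)}{k(k-1)} .
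\end{equation}
The parameters are \emph{admissible} if $r$ and $b$ are integers. The incidence matrix of a design is a $v\times b$ zero-one matrix with column sums $k$, row sums $r$, and all inner products of distinct rows equal to $\lambda$. Thus a design is a matrix with constant line sums, as in \cite{FJLS}, that has a prescribed Gram matrix.

Deciding which admissible parameters are realized is the central problem of design theory. Admissibility alone is not enough: Fisher's inequality requires $b\ge v$ when $k<v$, and the Bruck--Ryser--Chowla theorem excludes some cases with $b=v$. Wilson \cite{Wilson75} proved that admissibility suffices when $v$ is large in terms of $k$ and $\lambda$, and Keevash \cite{Keevash} extended this to designs of higher strength. These theorems do not apply when $k$ is comparable to $v$.

For such $k$, Wilson \cite{Wilson73} and Graver and Jurkat \cite{GJ} showed that admissibility suffices if $\lambda$ is large in terms of $v$. To our knowledge, the best general bound comes from the local limit theorem of Kuperberg, Lovett and Peled \cite{KLP}. It gives a design whenever $b\ge v^{c}$, where $c$ is a large absolute constant. Their theorem needs more blocks than there are constraints, so it cannot reach below $b\approx v^2$. On the other hand, $b=v(v-1)$ is admissible for all $v$ and $k$, so it never reaches the smallest admissible value. We come within a logarithmic factor of Fisher's inequality.

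\begin{theorem}\label{thm:design}
For every $\eps\in(0,1/2]$ there is a $C$ such that the following holds. Suppose that $v\ge C$, that $\eps v\le k\le(1-\eps)v$, and that $(v,k,\lambda)$ is admissible with
\[
b\ge Cv\log v .
\]
Then a $2$-$(v,k,\lambda)$ design exists. Moreover, the number of incidence matrices of such designs is at least $\binom vk^{b}\exp(-Cv^2\log^2b)$.
\end{theorem}

The count is trivially at most $\binom vk^b$, so the theorem determines its logarithm asymptotically once $b\gg v\log^2v$. For most $k$, even the smallest admissible $b$ exceeds $Cv\log v$. In those cases the existence problem is settled completely.

\begin{corollary}\label{cor:most}
Fix $\eps\in(0,1/2]$. For each $v$, all but $v^{o(1)}$ of the integers $k\in[\eps v,(1-\eps)v]$ have the following property: for every $\lambda$, a $2$-$(v,k,\lambda)$ design exists if and only if $(v,k,\lambda)$ is admissible.
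\end{corollary}

\subsubsection{Set systems with prescribed intersections}

Our method does not use the symmetry of the target Gram matrix.

\begin{theorem}\label{thm:gram}
For every $\eps\in(0,1/2]$ there are $c,C>0$ such that the following holds for $v\ge2$ and $b\ge Cv\log v$. Let $G$ be a symmetric $v\times v$ integer matrix with $\rho_i:=G_{ii}/b\in[\eps,1-\eps]$ for all $i$. Let $F$ be the matrix with zero diagonal and off-diagonal entries $F_{ij}=G_{ij}/b-\rho_i\rho_j$. If
\[
\|F\|_{\mathrm{op}}\le c/\sqrt{\log b},
\]
then there are sets $X_1,\dots,X_v\subseteq[b]$ with $|X_i\cap X_j|=G_{ij}$ for all $i,j$.
\end{theorem}

For independent random sets, $\|F\|_{\mathrm{op}}$ is typically $O(\sqrt{v/b})$. Hence the theorem covers the whole range of typical fluctuations. Local limit theorems for the Gram matrix of sign vectors were previously proved by de Launey and Levin \cite{dLL} for $b$ a large power of $v$, and by Davis \cite{Davis} in the cubic regime. Those papers give asymptotic formulas for the number of partial Hadamard matrices, which we do not.

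\begin{remark}
The order $v\log v$ in Theorem~\ref{thm:gram} is optimal. Let $4\mid b$ and $v\le b\le v^2$. Take $G_{ii}=b/2$ and $G_{ij}=b/4+Z_{ij}$, where $Z$ is a symmetric integer matrix with zero diagonal and entries in $[-h,h]$. At least half of these matrices $Z$ have norm $O(h\sqrt v)$, so for a suitable $h\ge v^{1/2-o(1)}$ at least half of them satisfy the hypothesis. There are only $2^{vb}$ set systems. Hence the conclusion forces $b\ge(1/4-o(1))\,v\log_2v$.
\end{remark}

\subsubsection{Further directions and related work}

Our results are limited to pairwise constraints and to blocks of linear size, and the proof gives no efficient algorithm. Comparing the entropy of the blocks with the number of constraints suggests two extensions. The condition $\lambda\ge Ck\log v$ should suffice for every $k$, and $b\ge Cv^{t-1}\log v$ should suffice for dense designs of any fixed strength $t$. We prove neither.

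From \cite{FJLS} we take the plan of reducing a model with constant line sums to Rademacher sums and then excluding structured vectors by a union bound. We do not use the counting theorem of that paper. Fourier analysis was applied to exact balancing in \cite{dLL,KLP}, and to the discrepancy of random matrices in \cite{HR,FS}. For matrices with independent entries, almost perfect balancing with $b\ge Cv\log v$ is known from the second moment method \cite{Pot,ANW}. Rounding one binary digit at a time is due to Beck and Spencer \cite{BS}; see also \cite{LSV}. Adding one point at a time, guided by a fractional solution, is the idea behind Baranyai's theorem \cite{Baranyai}. Subgaussian random signings are familiar from discrepancy theory \cite{BDGL}. The new ingredients are a subgaussian law on \emph{exact} solutions, and the fact that this law reproduces the hypotheses needed to construct it.

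\bigskip
\noindent\textbf{Organization:} Section~\ref{sec:balance} proves Theorem~\ref{thm:balance}. Section~\ref{sec:round} turns it into a procedure that rounds a fractional vector while preserving linear constraints exactly. Sections~\ref{sec:gram} and~\ref{sec:design} prove Theorems~\ref{thm:gram} and~\ref{thm:design}, and each begins with an overview.

\bigskip
\noindent\textbf{Notation:} We write $[b]=\{1,\dots,b\}$ and $\one$ for the all-ones vector. Logarithms are natural unless a base is shown. The hypothesis $b\ge Cv\log v$ with $v\ge 2$ implies $b\ge C'v\log b$, where $C'\to\infty$ as $C\to\infty$. Throughout, we assume that $b/(v\log b)$ is sufficiently large in terms of all other constants. In particular, $b$ is large.

\section{Proof of the balancing theorem}\label{sec:balance}

We compare the characteristic function of $\xi$ with a log-concave function that agrees with it exactly near the origin. This avoids any Gaussian approximation.

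\begin{proof}[Proof of Theorem~\ref{thm:balance}]
Let $V=\Span\cL$, let $D=\dim V\le v$, and let $\mathcal F\subseteq V$ be the Voronoi cell of $\cL$. The volume of $\mathcal F$ is $\det\cL\le b^{v/2}$, by Hadamard's inequality. Since $\xi\equiv\mu\pmod2$, the function $u\mapsto e^{\pi i\langle\xi,u\rangle}$ is a character of $V/\cL$. It is trivial exactly when $\xi\perp\cL$. Therefore
\begin{equation}\label{eq:fourier}
\E\big[e^{\langle w,\xi\rangle}1_{\xi\perp\cL}\big]=\frac1{\det\cL}\int_{\mathcal F}\prod_{l=1}^b\cosh(w_l+\pi iu_l)^{\mu_l}\,du .
\end{equation}

Let $g(t)=\max\{|\cos\pi t|,2^{-1/2}\}$ and $P(u)=\prod_lg(u_l)^{\mu_l}$. For real $a$ and $t$,
\[
|\cosh(a+\pi it)|^2=\cos^2\pi t+\sinh^2a\le g(t)^2\cosh2a\le g(t)^2e^{2a^2}.
\]
Hence the integrand in \eqref{eq:fourier} is at most $e^{2|w|^2}P(u)$ in absolute value. Since $g(t)\le e^{-\|t\|^2}$, goodness gives
\begin{equation}\label{eq:Pbound}
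P(u)\le\exp\big(-\kappa^3\min\{b,|u|^2\}\big)\qquad(u\in\mathcal F).
\end{equation}
Applying goodness to short vectors and rescaling also gives $\sum_l\mu_lu_l^2\ge\kappa^3|u|^2$ for all $u\in V$.

Let $\psi$ be the even $C^2$ function that equals $-\log\cos\pi t$ on $[-1/4,1/4]$ and has $\psi''=2\pi^2$ elsewhere. Then $\pi^2\le\psi''\le2\pi^2$ everywhere. Put
\[
H(u)=\exp\Big(-\sum_l\mu_l\psi(u_l)\Big),\qquad Z=\int_VH .
\]
We have $e^{-2\pi^2|u|^2}\le H(u)\le e^{-\kappa^3|u|^2}$ on $V$, and so $Z\ge(2\pi)^{-v/2}$. Let $\nu$ be the probability measure on $V$ with density $H/Z$. It is symmetric, and the Hessian of $-\log H$ on $V$ is at least $\pi^2\kappa^3I$. By the Brascamp--Lieb variance inequality \cite{BL}, the covariance of every exponential tilt of $\nu$ is at most $(\pi^2\kappa^3)^{-1}I$. Consequently
\begin{equation}\label{eq:nu}
\E_\nu e^{\langle a,u\rangle}\le\exp\big(|\Pi a|^2/\kappa^3\big)\qquad(a\in\R^b),
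\end{equation}
where $\Pi$ is the orthogonal projection onto $V$.

For a large constant $C_1=C_1(\kappa)$, let
\[
\Omega=\{u\in V:|u|^2\le C_1v\},\qquad \Omega_0=\{u\in\Omega:|u_l|\le1/4\text{ for all }l\}.
\]
Note that $\Omega_0\subseteq\mathcal F$ because $\cL\subseteq\Z^b$. On $\Omega_0$, the functions $P$, $H$ and $\prod_l\cos(\pi u_l)^{\mu_l}$ coincide. We claim that
\begin{equation}\label{eq:errors}
\int_{\mathcal F\setminus\Omega_0}P\le Z/5\qquad\text{and}\qquad\int_{V\setminus\Omega_0}H\le Z/5 .
\end{equation}

\emph{Outside $\Omega$.} By \eqref{eq:Pbound} and the upper bound on $H$, this region contributes to either integral at most
\[
\int_{V\setminus\Omega}e^{-\kappa^3|u|^2}du+b^{v/2}e^{-\kappa^3b}
\le e^{-\kappa^3C_1v/2}(2\pi/\kappa^3)^{v/2}+b^{v/2}e^{-\kappa^3b}\le Z/10 ,
\]
if $C_1$ and $C$ are large.

\emph{Inside $\Omega$.} For $u\in\Omega\setminus\Omega_0$, let $S=S(u)=\{l:|u_l|>1/4\}$ and $s=|S|\ge1$. Flatness gives
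\[
\frac s{16}\le|u_S|^2\le KC_1\cdot\frac vb\cdot\big(v+s\log(eb)\big).
\]
For large $C$, this forces $s\log(eb)\le v$.

Fix a set $S$ with $1\le s\le v/\log(eb)$. By flatness, $|\Pi a|^2\le(2Kv/b)|a|^2$ for every $a$ supported on $S$. Let $\beta=2\pi^2+48\log b$, and let $\gamma$ be a standard Gaussian vector in $\R^S$. By \eqref{eq:nu},
\[
\E_\nu e^{\beta|u_S|^2}=\E_\gamma\E_\nu e^{\sqrt{2\beta}\langle\gamma,u\rangle}
\le\E_\gamma\exp\Big(\frac{4\beta Kv}{\kappa^3b}|\gamma|^2\Big)\le2^s ,
\]
again for large $C$. If $S(u)=S$, then both $P(u)$ and $H(u)$ are at most $H(u)e^{2\pi^2|u_S|^2}$, and $|u_S|^2\ge s/16$. Thus the vectors with $S(u)=S$ contribute at most $Z(2b^{-3})^s$. Summing over $S$ gives at most $Z\sum_{s\ge1}(2b^{-2})^s\le Z/10$. This proves \eqref{eq:errors}.

Taking $w=0$ in \eqref{eq:fourier} and using \eqref{eq:errors}, we obtain
\[
\Pr(\xi\perp\cL)\ge\frac{3Z}{5\det\cL}\ge\frac35(2\pi b)^{-v/2}\ge b^{-v}.
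\]
For general $w$, the right side of \eqref{eq:fourier} is at most $\frac65e^{2|w|^2}Z/\det\cL$. Hence
\[
\E[e^{\langle w,\xi\rangle}\mid\xi\perp\cL]\le2e^{2|w|^2},
\]
which suffices when $|w|\ge1$. For $0<|w|<1$, we use the symmetry of the conditional law and the inequality $\cosh(ty)-1\le t^2(\cosh y-1)$, valid for $0\le t\le1$. Comparing $w$ with $w/|w|$ then gives the bound $1+(2e^2-1)|w|^2\le e^{20|w|^2}$.
\end{proof}

\section{Exact rounding}\label{sec:round}

Fix $K$ and $\kappa$. For $q\in[0,1]^b$, let $A(q)=\{l:0<q_l<1\}$ be the set of \emph{active} coordinates. The following randomized procedure takes a binary lattice $\cL$ and a vector $p\in\R^b$ with $\langle p,y\rangle\in\Z$ for all $y\in\cL$. It either halts or outputs $x\in\{0,1\}^b$ with $x-p\perp\cL$.

\medskip
\emph{Initial step.} Halt unless $p\in[0,1]^b$, the lattice $\cL$ is $K$-flat, and $A=A(p)$ is $\kappa$-good.

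Otherwise, let $y_1,\dots,y_D$ be a basis of $\cL$. The map $z\mapsto(\langle z,y_j\rangle)_j$ from $\Z^A$ to $\Z^D$ is onto. Indeed, if it were not, some $u=\sum\theta_jy_j$ with $\theta\notin\Z^D$ would be integral on $A$, contradicting goodness. Hence the affine space
\[
\{q\in\R^b: q-p\perp\cL,\ q_l=p_l\text{ for }l\notin A\}
\]
contains an integer point. It is a translate of a rational subspace, so its points in $2^{-L}\Z^b$ form an arbitrarily fine lattice in it as $L$ grows. For a large $L\ge2\log_2b$, we may therefore choose a random $q^L\in2^{-L}\Z^b\cap[0,1]^b$ in this space such that
\[
\E q^L=p,\qquad|q^L-p|\le b^{-2},\qquad A(q^L)=A .
\]

\medskip
\emph{Steps $a=L,L-1,\dots,1$.} We are given $q^a\in2^{-a}\Z^b\cap[0,1]^b$ with $q^a-p\perp\cL$. Halt unless $A(q^a)$ is $\kappa$-good.

Otherwise, set $\mu_l=0$ for inactive $l$. For active $l$, set $\mu_l=1$ if $2^aq^a_l$ is odd and $\mu_l=2$ if it is even. Then $\mu\equiv2^aq^a\pmod2$, so $\langle\mu,y\rangle\equiv2^a\langle p,y\rangle\equiv0\pmod 2$ for all $y\in\cL$. Draw $\xi$ as in Theorem~\ref{thm:balance}, conditioned on $\xi\perp\cL$, and put
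\[
q^{a-1}=q^a+2^{-a}\xi\in2^{-a+1}\Z^b\cap[0,1]^b .
\]

\medskip
The output is $x=q^0$. The \emph{displacement} $d$ is the last vector produced minus $p$, and $d=0$ if the procedure halts at once. Always $d\perp\cL$, and $d$ vanishes on the inactive coordinates of $p$. Every $q^a$ that is produced satisfies
\begin{equation}\label{eq:close}
\max_l|q^a_l-p_l|\le b^{-2}+2^{1-a}.
\end{equation}

\begin{lemma}\label{lem:subg}
For every $w\in\R^b$, we have $\E e^{\langle w,d\rangle}\le e^{8|w|^2}$.
\end{lemma}

\begin{proof}
The initial step contributes a factor of at most $e^{|w|^2/2}$, by Hoeffding's lemma. Conditionally on the past, step $a$ contributes at most $\exp(20\cdot4^{-a}|w|^2)$, by Theorem~\ref{thm:balance}. Finally, $1/2+20/3<8$.
\end{proof}

The next lemma says that a constant proportion of any large set of coordinates stays active to the end and then takes prescribed values.

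\begin{lemma}\label{lem:steer}
Let $8/b\le\delta\le1/2$ and $h=\lceil\log_2(8/\delta)\rceil$. Let $T\subseteq[b]$ satisfy $p_l\in[\delta,1-\delta]$ for all $l\in T$, and let $z\in\{0,1\}^T$. With probability at least $1-hb^v\exp(-4^{-h}|T|/16)$, the following both hold.
\begin{enumerate}
\item Every $q^a$ with $a\ge1$ that is produced has at least $4^{-h}|T|$ active coordinates in $T$.
\item If there is an output $x$, then $x_l=z_l$ for at least $4^{-h}|T|$ indices $l\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:close}, all of $T$ is active in $q^a$ for $a\ge h$. Consider one of the steps $a=h,\dots,1$, and first draw $\xi$ without conditioning. If $a\ge2$, each active coordinate stays active with probability at least $1/2$. If $a=1$, each active coordinate $l\in T$ takes the value $z_l$ with probability $1/2$. These events are independent. By Chernoff's inequality, among $n$ active coordinates of $T$, fewer than $n/4$ succeed with probability at most $e^{-n/16}$. Conditioning on $\xi\perp\cL$ multiplies this probability by at most $b^v$. Now take a union bound over the $h$ steps.
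\end{proof}

\begin{lemma}\label{lem:atom}
Suppose that every active coordinate of $p$ lies in $[1/v,1-1/v]$. Then each $x\in\{0,1\}^b$ is the output with probability at most $b^{4v\log b}\prod_lp_l^{x_l}(1-p_l)^{1-x_l}$.
\end{lemma}

\begin{proof}
Condition on $q=q^a$, where $a=\lceil2\log_2b\rceil$. If the remaining steps were run without conditioning or halting, the coordinates would be independent martingales ending in $\{0,1\}$. The output would then be $x$ with probability $\prod_lq_l^{x_l}(1-q_l)^{1-x_l}$. By \eqref{eq:close}, this is at most $(1+3v/b^2)^b\le e^3$ times the corresponding product for $p$. The conditioning costs a factor of at most $b^{va}$.
\end{proof}

Finally, goodness needs to be checked only on a net. Let $N=\{0,b^{-3},2b^{-3},\dots,1-b^{-3}\}$.

\begin{lemma}\label{lem:net}
Let $\cL$ be generated by linearly independent $y_1,\dots,y_D\in\{0,1\}^b$, and let $\kappa'\in(0,1)$ be a constant. Suppose that, for each $u=\sum\theta_jy_j$ with $\theta\in N^D$, at least $\kappa'b$ indices $l\in A$ satisfy $\|u_l\|\ge2\kappa'\Delta(u)$. Then $A$ is $\kappa'$-good.
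\end{lemma}

\begin{proof}
Both $\Delta(u)$ and $\|u_l\|$ depend only on $u$ modulo $\cL$. On the ball $|u|\le1/4$, both are homogeneous in $u$. It therefore suffices to consider $u$ with $\Delta(u)\ge1/(4\sqrt b)$. Modulo $\cL$, some net vector $u'$ differs from $u$ by at most $b^{-2}$ in each coordinate, and hence $\Delta(u')\ge\Delta(u)-b^{-2}$. The indices provided for $u'$ satisfy $\|u_l\|\ge2\kappa'\Delta(u)-3b^{-2}\ge\kappa'\Delta(u)$.
\end{proof}

\section{Set systems with prescribed intersections}\label{sec:gram}

\subsection{Overview of the proof and preliminary reductions}

We construct the rows $x_1,x_2,\dots\in\{0,1\}^b$ one at a time. Put $x_0=\one$ and $G_{i0}=G_{ii}$. Let $\cL_i$ be the lattice generated by $x_0,\dots,x_i$, and let $V_i$ be its span.

Given $x_0,\dots,x_{i-1}$, let $p_i$ be the vector in $V_{i-1}$ with $\langle p_i,x_j\rangle=G_{ij}$ for $0\le j<i$. We obtain $x_i$ by rounding $p_i$ with respect to $\cL_{i-1}$. If the procedure does not halt, we say that row $i$ is \emph{complete}. In that case $x_i$ has the required inner products with all earlier rows, and $|x_i|^2=\langle x_i,\one\rangle=G_{ii}$. So it suffices to show that, with positive probability, the process never halts.

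Let $d_0=\one$, and let $d_i$ be the displacement in row $i$. After a halt, all later displacements are defined to be zero. We use two facts about these vectors.

First, if rows $1,\dots,i$ are complete, then $d_0,\dots,d_i$ is the Gram--Schmidt orthogonalization of $x_0,\dots,x_i$. In particular, the lengths $|d_j|$ are determined by $G$. In both of our applications we will check that
\begin{equation}\label{eq:lengths}
\sigma^2b\le|d_j|^2\le b,\qquad\text{where }\sigma^2=\eps/4 .
\end{equation}
We assume this for now. It also shows that the rows are linearly independent.

Second, Lemma~\ref{lem:subg} holds conditionally on the past. Let $j\ge1$, let $\theta_j,\theta_{j+1},\dots$ be fixed reals with sum of squares $t^2$, and let $w$ be a unit vector determined by the process before row $j$. Then, for $y>0$,
\begin{equation}\label{eq:tail}
\Pr\Big(\Big\langle\sum_{n\ge j}\theta_nd_n,\,w\Big\rangle\ge y\Big)\le\exp\Big(-\frac{y^2}{32t^2}\Big).
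\end{equation}

These two facts imply that $\cL_i$ is flat (Proposition~\ref{prop:flat}) and that all nearly full sets of columns are good (Proposition~\ref{prop:good}). Lemma~\ref{lem:steer} then shows that the active sets remain good (Proposition~\ref{prop:ordinary}). We run the process with $K=6000/\eps$ and with a constant $\kappa$ to be chosen later. The constants $\eta,\kappa_0,\kappa_1$ below depend only on $\eps$, and not on $\kappa$. The constant $C$ is chosen last.

\subsection{Eliminating localized vectors}

\begin{proposition}\label{prop:flat}
With probability at least $0.99$, the lattice $\cL_i$ is $K$-flat for every $i<v$ such that rows $1,\dots,i$ are complete.
\end{proposition}

\begin{proof}
Let $\Phi$ be the matrix with rows $d_1,\dots,d_{v-1}$, and let $\Phi_S$ be its restriction to the columns in $S$. Write $X_s=v+s\log(eb/s)$. The unit spheres of $\R^{v-1}$ and $\R^S$ have $1/4$-nets of sizes at most $9^v$ and $9^{|S|}$. The norm $\|\Phi_S\|_{\mathrm{op}}$ is at most twice the maximum of $\theta^T\Phi_Sw$ over these nets. By \eqref{eq:tail} with $y^2=320X_s$, the probability that $\|\Phi_S\|_{\mathrm{op}}^2>1280X_{|S|}$ for some $S$ is at most
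\[
\sum_{s\ge1}(eb/s)^s\,9^{v+s}e^{-10X_s}\le0.01 .
\]
Outside this event, every $u=\sum_{j\le i}\theta_jd_j$ satisfies $|u_S|^2\le(|S|+1280X_{|S|})|\theta|^2$. Since $|u|^2\ge\sigma^2b|\theta|^2$ by \eqref{eq:lengths}, flatness follows.
\end{proof}

\subsection{Eliminating nearly integral vectors}

Choose $\eta=\eta(\eps)\in(0,1/10)$ so small that the following two statements hold.
\begin{itemize}
\item There are at most $\exp(\eps b/2000)$ sets $E\subseteq[b]$ with $|E|\le4\eta b$.
\item For each such $E$, every $u$ in the span of a $K$-flat lattice satisfies $|u_E|\le|u|/10$.
\end{itemize}
Let
\[
B_i=\{l:p_{i,l}\in[\eps/2,1-\eps/2]\},
\]
and call row $i$ \emph{central} if $|B_i|\ge(1-\eta)b$.

\begin{proposition}\label{prop:good}
There is a $\kappa_0=\kappa_0(\eps)>0$ such that, with probability at least $0.99$, the following holds for every $i<v$. If rows $1,\dots,i$ are complete and central and $\cL_i$ is $K$-flat, then every set of at least $(1-\eta)b$ columns is $\kappa_0$-good for $\cL_i$.
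\end{proposition}

\begin{proof}
Put $\tau=\eps\sqrt\eta/8$ and $\zeta=\sigma\tau/10$. By subtracting integer multiples of $x_i,x_{i-1},\dots,x_0$ in this order, we may reduce any vector of $V_i$ modulo $\cL_i$ to the form
\[
u=\sum_{j=0}^i\theta_jd_j,\qquad|\theta_j|\le1/2 .
\]
Then $\Delta(u)\le\min\{1,|\theta|\}$. We will show that more than $2\eta b$ indices satisfy $\|u_l\|\ge\frac\zeta2\min\{1,|\theta|\}$. This proves the proposition with $\kappa_0=\min\{\eta,\zeta/2\}$.

We use the following observation twice. If $\gamma$ is a combination of the $d_j$ whose coefficient vector has norm at most $\tau$, then $|\gamma|^2\le\tau^2b$. Hence $|\gamma_l|\le\eps/8$ for all but at most $\eta b$ indices.

\medskip
\emph{Case 1: $\theta_1^2+\dots+\theta_i^2\le\tau^2$.} Here $u=\theta_0\one+\gamma$ with $\gamma$ as above, and we may assume that $\theta\ne0$. If $|\theta_0|\ge1/4$, then $\|u_l\|\ge1/8$ for all but $\eta b$ indices, and we are done. Otherwise, $\|u_l\|=|u_l|$ for all but $\eta b$ indices. If the claim failed, we would have $|u_l|<\zeta|\theta|$ outside a set $E$ of size at most $3\eta b$. This would give
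\[
0.9\,\sigma|\theta|\sqrt b\le0.9|u|\le|u_{[b]\setminus E}|\le\zeta|\theta|\sqrt b,
\]
which is false.

\medskip
\emph{Case 2: $\theta_1^2+\dots+\theta_i^2>\tau^2$.} Round each $\theta_j$ away from zero to a multiple of $1/(2b^2)$. This preserves the case assumption and changes each $u_l$ by at most $1/b$. So it suffices to show, for each of at most $b^{3v}$ grid points $\theta$, that more than $2\eta b$ indices satisfy $\|u_l\|\ge\zeta$.

Let $j\ge1$ be the largest index for which $t^2:=\sum_{n\ge j}\theta_n^2$ exceeds $\tau^2$. Write $u=\alpha+\beta$, where
\[
\alpha=\sum_{n<j}\theta_nd_n,\qquad\beta=\sum_{n\ge j}\theta_nd_n=\theta_jd_j+\gamma .
\]
The observation applies to $\gamma$. For $l\in B_j$ we have $|\theta_jd_{j,l}|\le1/2-\eps/4$. Since row $j$ is central, $|\beta_l|\le1/2-\eps/8$ for all but $2\eta b$ indices.

Suppose that the claim fails for $\theta$. Then there is a set $E$ with $|E|\le4\eta b$ such that
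\[
|\beta_l|\le1/2-\eps/8\quad\text{and}\quad\|\alpha_l+\beta_l\|<\zeta\qquad\text{for all }l\notin E .
\]
Define $w\in\R^b$ as follows. For $l\in E$, put $w_l=0$. For $l\notin E$, let $w_l$ be the representative of $-\alpha_l$ modulo $1$ in $(-1/2,1/2]$. As $\zeta\le\eps/8$, we have $|w_l-\beta_l|<\zeta$ for $l\notin E$. Also $|\beta|\ge\sigma t\sqrt b\ge10\zeta\sqrt b$. Hence
\[
|w-\beta|\le\zeta\sqrt b+|\beta_E|\le|\beta|/5,
\]
and therefore
\begin{equation}\label{eq:corr}
\langle\beta,w/|w|\rangle\ge|w|-|w-\beta|\ge\tfrac35|\beta|\ge\tfrac12\sigma t\sqrt b .
\end{equation}
For fixed $\theta$ and $E$, the vector $w$ is determined before row $j$. By \eqref{eq:tail}, the left side of \eqref{eq:corr} is at least $\frac12\sigma t\sqrt b$ with probability at most $\exp(-\eps b/512)$. A union bound over $i$, $\theta$ and $E$ completes the proof.
\end{proof}

\subsection{The active sets remain good}

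\begin{proposition}\label{prop:ordinary}
There is a $\kappa_1=\kappa_1(\eps)>0$ such that, with probability at least $0.99$, the following holds for every $i<v$. If rows $1,\dots,i$ are complete and $B_{i+1}$ is $\kappa_0$-good for $\cL_i$, then every active set tested while rounding $p_{i+1}$ is $\kappa_1$-good for $\cL_i$.
\end{proposition}

\begin{proof}
Let $h=\lceil\log_2(16/\eps)\rceil$ and $\kappa_1=4^{-h}\kappa_0$. Condition on the first $i$ rows. For each net vector $u$ from Lemma~\ref{lem:net}, apply Lemma~\ref{lem:steer} with $\delta=\eps/2$ to the set
\[
T=\{l\in B_{i+1}:\|u_l\|\ge\kappa_0\Delta(u)\},
\]
which has at least $\kappa_0b$ elements. The total failure probability, over all $i$ and $u$, is at most $vb^{3v}\cdot hb^v\exp(-\kappa_1b/16)\le0.01$. Lemma~\ref{lem:net} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gram}}

Take $\kappa=\kappa_1$ and $c=\eps^2/100$. The vectors $(x_i-\rho_i\one)/\sqrt b$ are required to have Gram matrix
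\[
\Sigma=\operatorname{diag}\big(\rho_i(1-\rho_i)\big)+F\succeq(\eps/4)I .
\]
Each $|d_i|^2/b$ is a Schur complement in a leading principal submatrix of $\Sigma$, so \eqref{eq:lengths} holds.

If rows $1,\dots,i-1$ are complete, then
\[
p_i=\rho_i\one+\sum_{1\le j<i}\tau_{ij}d_j,
\]
where the coefficients $\tau_{ij}$ depend only on $G$. Let $f=(F_{ij})_{j<i}$, and let $\Sigma'$ be the leading principal submatrix of $\Sigma$ of order $i-1$. Then
\[
|p_i-\rho_i\one|^2=b\,f^T(\Sigma')^{-1}f\le4b\|F\|_{\mathrm{op}}^2/\eps .
\]
By \eqref{eq:lengths}, this gives $\sum_j\tau_{ij}^2\le16\|F\|_{\mathrm{op}}^2/\eps^2$. Hence \eqref{eq:tail} shows that, for each $i$ and $l$,
\[
\Pr\Big(\Big|\sum_j\tau_{ij}d_{j,l}\Big|>\eps/2\Big)\le2\exp\Big(-\frac{\eps^4\log b}{2048c^2}\Big)\le2b^{-3}.
\]
So with probability at least $0.99$, we have $B_i=[b]$ for every row $i$ that is reached.

Suppose that this event and the events of Propositions~\ref{prop:flat}, \ref{prop:good} and~\ref{prop:ordinary} all hold, and that rows $1,\dots,i$ are complete. Then $p_{i+1}\in[0,1]^b$, the lattice $\cL_i$ is $K$-flat, and $B_{i+1}$ is $\kappa_0$-good. Therefore all active sets in row $i+1$ are $\kappa$-good, and that row is complete as well. By induction, the process produces $x_1,\dots,x_v$. Their supports are the required sets.\qed

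\section{Block designs}\label{sec:design}

\subsection{Overview of the proof and preliminary reductions}

We run the process of Section~\ref{sec:gram} with $G_{ii}=r$ and $G_{ij}=\lambda$ for $i\ne j$. Let $\rho=k/v$, and let
\[
s_i=k\one-x_1-\dots-x_i\in V_i
\]
record the number of points still missing from each block. The identities $kb=vr$ and $r(k-1)=\lambda(v-1)$ give
\[
\langle s_i,\one\rangle=(v-i)r,\qquad\langle s_i,x_j\rangle=(v-i)\lambda\quad(1\le j\le i).
\]
Consequently,
\[
p_{i+1}=\frac{s_i}{v-i}.
\]
Rounding does not change coordinates equal to $0$ or $1$. By induction, $0\le s_{i,l}\le v-i$ for all $l$, and so $p_{i+1}\in[0,1]^b$ automatically. Once rows $1,\dots,v-1$ are complete, the vector $x_v:=s_{v-1}$ lies in $\{0,1\}^b$. It has the required inner products, and it makes every column sum equal to $k$.

The same identities give $|p_{i+1}|^2=\lambda+(r-\lambda)/(v-i)$. Hence
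\[
|d_{i+1}|^2=(r-\lambda)\Big(1-\frac1{v-i}\Big).
\]
Since $r-\lambda\ge\rho(1-\rho)b\ge\eps b/2$, condition \eqref{eq:lengths} holds for rows $1,\dots,v-1$. Since $\lambda\le\rho^2b$, we also have
\[
|p_{i+1}-\rho\one|^2=|p_{i+1}|^2-\rho^2b\le\frac b{v-i}.
\]
Put
\[
m=\lceil4/(\eps^2\eta)\rceil,\qquad i^*=v-m,
\]
and assume that $v>m$. By the last estimate, rows $1,\dots,i^*+1$ are central, so the results of Section~\ref{sec:gram} apply to them.

In the remaining rows, many blocks are already decided and a separate argument is needed. There are only boundedly many such rows, so Lemma~\ref{lem:steer} lets us prescribe their entries in a constant proportion of the columns.

Row $v-1$ requires one change to the process, because one of its constraints is redundant. We round $p_{v-1}=s_{v-2}/2$ with respect to $\cL_{v-3}$ instead of $\cL_{v-2}$. The displacement $d$ is supported on $\{l:s_{v-2,l}=1\}$ and is orthogonal to $\one$, so it is orthogonal to $s_{v-2}$. It is also orthogonal to $s_{v-3}\in V_{v-3}$. Hence it is orthogonal to $x_{v-2}=s_{v-3}-s_{v-2}$, as required.

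\subsection{The last rows}

Let $h=\lceil\log_2(8m)\rceil$, and take $\kappa=4^{-hm}\kappa_0$. Note that $\kappa\le\kappa_1$ and $2\kappa\le\kappa_0/(4m^2)$.

\begin{proposition}\label{prop:end}
With probability at least $0.99$, the following holds for every $i$ with $i^*<i\le v-2$, where $i'=\min\{i,v-3\}$. If rows $1,\dots,i$ are complete and $B_{i^*+1}$ is $\kappa_0$-good for $\cL_{i^*}$, then every active set tested while rounding $p_{i+1}$ is $\kappa$-good for $\cL_{i'}$.
\end{proposition}

\begin{proof}
Condition on rows $1,\dots,i^*$, and assume that they are complete and that $B:=B_{i^*+1}$ is $\kappa_0$-good for $\cL_{i^*}$. For $l\in B$, we have $2\le s_{i^*,l}\le m-2$, because $\eps m/2\ge2$.

Fix $i$, and let $R=\{i^*+1,\dots,i'\}$, which is nonempty. Call $z\in\{0,1\}^R$ a \emph{route} for column $l\in B$ if
\[
1\le s_{i^*,l}-\sum_{j\in R}z_j\le v-i'-1 .
\]
In words, the column is still active after its entries in $R$ are set to $z$. The possible weights of a route are the integers between
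\[
\max\{0,\ s_{i^*,l}-(v-i')+1\}\qquad\text{and}\qquad\min\{|R|,\ s_{i^*,l}-1\}.
\]
We have $|R|=m-(v-i')\ge1$, $v-i'\ge3$ and $2\le s_{i^*,l}\le m-2$. So this range contains two consecutive integers. It follows that, for each $j\in R$, the column has two routes that differ only in position $j$.

Fix a net point $\theta\in N^{i'+1}$, and write
\[
u=u^*+\sum_{j\in R}\theta_jx_j,\qquad u^*=\sum_{j\le i^*}\theta_jx_j .
\]
Let $M$ be the maximum of $\Delta_{\cL_{i^*}}(u^*)$ and the numbers $\|\theta_j\|$ for $j\in R$. Whatever the rows in $R$ turn out to be, the triangle inequality gives $\Delta_{\cL_{i'}}(u)\le mM$. We now choose a set $T\subseteq B$ and a route for each $l\in T$.
\begin{itemize}
\item Suppose that $\|\theta_j\|\ge\kappa_0M/(2m)$ for some $j\in R$. Take $T=B$. Of two routes that differ only in position $j$, at least one gives $\|u_l\|\ge\|\theta_j\|/2$. Choose that one.
\item Otherwise, $M=\Delta_{\cL_{i^*}}(u^*)$. Take $T=\{l\in B:\|u^*_l\|\ge\kappa_0M\}$, with arbitrary routes. Each of them gives $\|u_l\|\ge\kappa_0M/2$.
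\end{itemize}
In both cases $|T|\ge\kappa_0b$, and every column of $T$ that follows its route satisfies
\[
\|u_l\|\ge\frac{\kappa_0}{4m^2}\,\Delta_{\cL_{i'}}(u)\ge2\kappa\,\Delta_{\cL_{i'}}(u).
\]
If $i=v-2$, then each route ends with $s_{v-3,l}\in\{1,2\}$. We extend it by the entry $s_{v-3,l}-1$ in row $v-2$, so that $s_{v-2,l}=1$.

A column that follows its route is active at the start of row $i+1$, and hence at the start of every earlier row. So its coordinate in each of $p_{i^*+1},\dots,p_{i+1}$ lies in $[1/m,1-1/m]$. Apply Lemma~\ref{lem:steer} with $\delta=1/m$ to these rows in turn, each time to the columns of $T$ that have followed their routes so far. There are fewer than $m$ such rows. Except with probability $mhb^v\exp(-\kappa b/16)$, every active set tested in row $i+1$ contains at least $\kappa b$ columns of $T$ that have followed their routes. A union bound over $i$ and the at most $b^{3v}$ net points, followed by Lemma~\ref{lem:net}, completes the proof.
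\end{proof}

\subsection{Proof of Theorem~\ref{thm:design}}

With probability at least $1/2$, the events of Propositions~\ref{prop:flat}, \ref{prop:good}, \ref{prop:ordinary} and~\ref{prop:end} all hold. Assume that they do, and suppose that rows $1,\dots,i$ are complete for some $i\le v-2$. By Proposition~\ref{prop:flat}, the lattice used for row $i+1$ is $K$-flat.

If $i\le i^*$, then rows $1,\dots,i+1$ are central. So $B_{i+1}$ is $\kappa_0$-good for $\cL_i$ by Proposition~\ref{prop:good}, and row $i+1$ is complete by Proposition~\ref{prop:ordinary}. If $i>i^*$, then $B_{i^*+1}$ is $\kappa_0$-good for $\cL_{i^*}$ for the same reason, and row $i+1$ is complete by Proposition~\ref{prop:end}. Thus the process produces the incidence matrix of a design with probability at least $1/2$.

For the count, fix an incidence matrix, with rows $x_i$ and associated vectors $p_i$. For each column $l$,
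\[
\prod_{i=1}^vp_{i,l}^{x_{i,l}}(1-p_{i,l})^{1-x_{i,l}}=\binom vk^{-1},
\]
since this product is the probability of obtaining that column by sampling without replacement. By Lemma~\ref{lem:atom}, the process produces the given matrix with probability at most $b^{4v^2\log b}\binom vk^{-b}$. Hence there are at least $\frac12\binom vk^b\exp(-4v^2\log^2b)$ incidence matrices.\qed

\subsection{Proof of Corollary~\ref{cor:most}}

Admissibility is always necessary, and we may assume that $v$ is large. Let $g=\gcd(v(v-1),k(k-1))$. By \eqref{eq:param}, every admissible $b$ is a multiple of $v(v-1)/g$. So Theorem~\ref{thm:design} applies to every admissible $\lambda$ unless $g>y:=(v-1)/(C\log v)$.

Let $n$ be the number of divisors of $v(v-1)$, so that $n=v^{o(1)}$. For a given divisor $g$, the congruence $k(k-1)\equiv0\pmod g$ has two solutions modulo each prime power in the factorization of $g$. It therefore has at most $n$ solutions modulo $g$. Hence the number of $k\le v$ for which $g>y$ is at most $n^2(v/y+1)=v^{o(1)}$.\qed

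\end{document}
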